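\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{{\rm i}}
\newcommand{\DC}{{\rm DC}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\bi}{\mathbf i}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{The Regularity Threshold for Absolutely Continuous Spectrum and Ballistic Transport in One-Dimensional Quasi-Periodic Schr\"odinger Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how regular $V:\T^d\to\R$ has to be for the equation
$$\ii\partial_t q(x,t)=-\partial_x^2q(x,t)+\lambda V(\theta+\omega x)q(x,t),\quad x\in\R,$$
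to have absolutely continuous spectrum and ballistic transport for almost every $\omega\in\R^d$. The threshold is $\frac{d-2}{2}$ derivatives. Above it, most states of high energy are Bloch waves, and the diffusion norm of every non-zero compactly supported $H^1$ initial state grows linearly. For two frequencies this covers every H\"older continuous $V$, and many discontinuous ones. Below the threshold, a generic $V$ has no absolutely continuous spectrum and its phase-averaged transport is slower than ballistic. For the lattice model with $d$ frequencies, the threshold for absolutely continuous spectrum is $\frac d2$.
\end{abstract}

\section{Introduction and main results}

The subject of this paper is the equation
\begin{equation}\label{eq}
\ii\partial_tq=Hq,\qquad H=H_{\lambda,\omega,\theta}=-\partial_x^2+\lambda V(\theta+\omega x)\ \ {\rm on}\ L^2(\R).
\end{equation}
Here $d\ge2$, $V$ is a real bounded Borel function on $\T^d=(\R/2\pi\Z)^d$, $\lambda\in\R$, $\theta\in\T^d$, and $\omega\in\R^d$ is rationally independent. For $0<\gamma\le1$ and $\tau>d-1$ we write $\omega\in\DC(\gamma,\tau)$ if
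$$|n\cdot\omega|\ge\gamma|n|^{-\tau},\qquad n\in\Z^d\setminus\{0\}.$$
The spreading of a solution is measured by the diffusion norm
$$\|q(t)\|_D:=\Big(\int_\R x^2|q(x,t)|^2dx\Big)^{\frac12}.$$
Call $q(0)$ {\it admissible} if $q(0)\in H^1(\R)$ and $\|q(0)\|_D<\infty$. For such data $\|q(t)\|_D=O(t)$ \cite{RS}, and one speaks of ballistic transport when the growth is exactly linear. See \cite{DMY} for a survey.

For analytic $V$ and Diophantine $\omega$, Dinaburg and Sinai \cite{DS} constructed Bloch waves on a large set of high energies, and Eliasson \cite{E} proved that the spectrum is purely absolutely continuous when $\lambda$ is small. In the latter setting Zhao \cite{Z} proved linear growth of $\|q(t)\|_D$, without the time average that appears in the Guarneri--Combes--Last bound \cite{Last}. Rough potentials behave differently. Damanik and Lenz \cite{DL}, following Avila and Damanik \cite{AD}, showed that for each $\omega$ a generic continuous $V$ has no absolutely continuous spectrum.

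Between these extremes, reducibility and purely absolutely continuous spectrum are known for small $C^k$ potentials when $k$ is a sufficiently large multiple of $\tau$; see \cite{CCYZ,Cai} for the lattice model. Ge and Kachkovskiy \cite{GK} deduce ballistic motion from sufficiently smooth reducibility. There is an obvious barrier at $d-1$ derivatives: for a given $\omega$ and a less regular $V$ of mean zero, even the linear equation $\omega\cdot\nabla Y=V$ may have no integrable solution. As far as we know, the regularity at which Bloch waves and ballistic motion disappear has not been determined.

\medskip

We determine it for almost every frequency, and it lies well below this barrier. Let $\rho(E)$ be the rotation number, so that $\rho/\pi$ is the integrated density of states.

\begin{Theorem}\label{thm1}
Let $d\ge2$, let $V$ be bounded, and assume one of the following.
\begin{itemize}
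\item[\rm(A)] $V\in H^s(\T^d)$ for some $s>\frac{d-2}2$, and $\omega$ lies outside a Lebesgue null set depending on $V$.
\item[\rm(B)] $\omega\in\DC(\gamma,\tau)$, and $|\hat V_n|=O(|n|^{-\tau-\epsilon})$ for some $\epsilon>0$.
\end{itemize}
Then for every $\lambda\in\R$ there is a Borel set $S\subset(0,\infty)$ of positive measure with the following properties.
\begin{itemize}
\item[\rm(1)] The measure of $[R,R+1]\setminus\rho(S)$ tends to $0$ as $R\to\infty$ with $\lambda$ fixed, and also as $\lambda\to0$ with $R\ge0$ fixed.
\item[\rm(2)] For almost every $\theta$ (every $\theta$ if $V$ is continuous) and all $E\in S$, the equation $Hu=Eu$ has two independent solutions $u,\bar u$ with $u(x)=e^{\ii\rho(E)x}f_E(\theta+\omega x)$ and $f_E$ H\"older continuous on $\T^d$. The part of $H$ in $S$ is purely absolutely continuous, of multiplicity two.
\item[\rm(3)] For these $\theta$, every admissible $q(0)$ with $\one_S(H)q(0)\ne0$ satisfies
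$$0<\liminf_{t\to\infty}\frac{\|q(t)\|_D}{t}\le\limsup_{t\to\infty}\frac{\|q(t)\|_D}{t}<\infty.$$
This applies to every non-zero compactly supported $q(0)\in H^1(\R)$.
\end{itemize}
\end{Theorem}

For $d=2$, any $s>0$ is allowed in (A). So the theorem applies to every H\"older continuous function on $\T^2$, whatever its exponent and size, and to the indicator function of any domain with piecewise smooth boundary. By (B), it applies to the indicator function of a disc for every $\omega\in\DC(\gamma,\tau)$ with $\tau<\frac32$, for instance $\omega=(1,\sqrt2)$.

The exponent in (A) cannot be lowered. Let ${\cal C}^s$ be the closure of $C^\infty(\T^d,\R)$ in the H\"older space $C^s$.

\begin{Theorem}\label{thm2}
Let $d\ge3$ and $0<s<\frac{d-2}2$. For $V$ in a dense $G_\delta$ subset of ${\cal C}^s$ and almost every $(\lambda,\omega)$, the operator $H_{\lambda,\omega,\theta}$ has no absolutely continuous spectrum for almost every $\theta$, and every admissible $q(0)$ satisfies
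$$\lim_{t\to\infty}\frac1{t^2}\int_{\T^d}\|q(t)\|_D^2\,d\theta=0.$$
\end{Theorem}

Much of the literature, including the transport results \cite{Z16,ZZ,GK}, concerns the lattice operator
\begin{equation}\label{lattice}
(H^{\rm lat}u)_n=u_{n+1}+u_{n-1}+\lambda V(\theta+n\alpha)u_n,\qquad \alpha\in\T^d.
\end{equation}
The same method gives its threshold.

\begin{Theorem}\label{thm3}
Let $d\ge1$. If $V\in H^s(\T^d)$ with $s>\frac d2$, then for almost every $\alpha$, all sufficiently small $|\lambda|$ and all $\theta$, $H^{\rm lat}$ has non-empty absolutely continuous spectrum. If $0<s<\frac d2$, then for $V$ in a dense $G_\delta$ subset of ${\cal C}^s$ it has none for almost every $(\lambda,\alpha,\theta)$.
\end{Theorem}

With one frequency the critical H\"older exponent is thus $\frac12$. This is also the critical Sobolev exponent of a jump, and jumps are known to destroy the absolutely continuous spectrum of $H^{\rm lat}$ \cite{DK}.

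\begin{Remark}
Unlike \cite{E,Cai}, we say nothing about the spectrum outside $S$. Since $\lambda$ is arbitrary, there may be exponentially decaying eigenfunctions \cite{FSW}, so some condition on $q(0)$ is needed in {\rm(3)}. We do not treat the critical exponents themselves. The thresholds refer to fixing $V$ first and then taking a typical frequency; we do not determine the H\"older threshold for a frequency fixed in advance.
\end{Remark}

\noindent{\bf Idea of proof.} The part of $V$ that oscillates on the scale $1/N$ has amplitude about $N^{-s}$. Along a typical line it resembles a weak random potential with localization length $N^{2s+1}$. The line returns within $1/N$ of its starting point after a length $N^{d-1}$. The threshold is the value of $s$ at which these two lengths agree.

For Theorem \ref{thm1} we run a KAM iteration in an $\ell^2$ norm in which each Fourier mode is weighted by its own small divisor. The nonlinear terms then cost only a logarithm. The potential is inserted one shell of modes at a time. The difficulty is that each new shell is multiplied by the conjugacy already built, which depends on $\omega$ and could move large Fourier coefficients onto resonances. We bound this effect by an explicit quantity $Z$ that does not involve the conjugacy, and show by a lattice point count that $Z^2$ is integrable in $\omega$.

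Several ingredients have earlier sources. Summing small divisors by means of their separation is due to R\"ussmann \cite{R75}. Slowly convergent KAM schemes are due to R\"ussmann and P\"oschel \cite{R10,P11}, and $\ell^2$ conditions were used to lower the regularity in a KAM theorem in \cite{P21}. The gain from averaging over $\omega$ is akin to velocity averaging \cite{GLPS}. For Theorem \ref{thm2} we use Gaussian sampling functions, as Chulaevsky and Sodin \cite{CS} do at large coupling, and a spectral gap argument in the manner of Shubin, Vakilian and Wolff \cite{SVW}.

\medskip

Section \ref{sec2} collects known facts and notation. Section \ref{sec3} contains the KAM scheme and Section \ref{sec4} the estimate of $Z$. Theorem \ref{thm1} is proved in Sections \ref{sec5} and \ref{sec6}, Theorem \ref{thm2} in Section \ref{sec7}, and Theorem \ref{thm3} in Appendix \ref{app}.

\section{Preliminaries}\label{sec2}

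\subsection{Schr\"odinger cocycle and rotation number}

Let $su(1,1)$ be the algebra of matrices $\left(\begin{smallmatrix}\ii a&b\\ \bar b&-\ii a\end{smallmatrix}\right)$ with $a\in\R$, $b\in\C$, and let $SU(1,1)$ be its group. For $k>0$ and $w=(u-\ii u'/k,\ u+\ii u'/k)^T$, the equation $Hu=Eu$ reads
\begin{equation}\label{system}
w'=\Big(kJ+\frac{\lambda V(\theta+\omega x)+k^2-E}{k}\,M\Big)w,\qquad
J=\begin{pmatrix}\ii&0\\0&-\ii\end{pmatrix},\quad M=\frac\ii2\begin{pmatrix}-1&-1\\1&1\end{pmatrix}.
\end{equation}
Write $\partial_\omega=\omega\cdot\nabla$. We say that $B:\T^d\to SU(1,1)$ {\it conjugates} $G$ to $\tilde G$ if $\partial_\omega B=GB-B\tilde G$ in the sense of distributions.

For a non-zero real solution $u$ and almost every $\theta$, the limit
$$\rho(E)=\lim_{x\to\infty}x^{-1}\arg w_1(x)$$
exists and does not depend on $u$, $k$ or $\theta$. It is a continuous non-decreasing function of $E$ \cite{JM,PF}.

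\subsection{Spectral transformation}

Let $T(x,E)=\left(\begin{smallmatrix}u_1&u_2\\u_1'&u_2'\end{smallmatrix}\right)$ be the fundamental matrix of $Hu=Eu$ with $T(0,E)=I$. There is a non-negative $2\times2$ matrix measure $\mu$ such that
\begin{equation}\label{transform}
q\mapsto g(E)=\int_\R q(x)\,(u_1,u_2)^T(x,E)\,dx
\end{equation}
is unitary from $L^2(\R)$ to $L^2(d\mu)$ and diagonalizes $H$. Its inverse is $q(x)=\int(u_1,u_2)(x,E)\,d\mu(E)\,g(E)$ \cite[Chapter 9]{CL}. We use the following facts, which hold for any bounded potential. Facts (F1) and (F3) also hold on the lattice.
\begin{itemize}
\item[(F1)] If all solutions are bounded for each $E$ in a Borel set $S$, then $\mu$ is absolutely continuous on $S$, and its density is positive definite almost everywhere on $S$ \cite{GP,G98,Si96}.
\item[(F2)] The singular part of $H$ has multiplicity one \cite{Kac,G98}.
\item[(F3)] If there is a sequence $x_K>0$ with $\|T(x_K,E)\|\to\infty$ for almost every $E$, then the operator on $(0,\infty)$ has no absolutely continuous spectrum \cite{LS}. If neither half-line operator has any, then $H$ has none.
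\end{itemize}
For admissible $q$ and $P=-\ii\partial_x$ we also have \cite{RS}
\begin{equation}\label{RS}
e^{\ii tH}xe^{-\ii tH}q=xq+2\int_0^te^{\ii t'H}Pe^{-\ii t'H}q\,dt',\qquad \|Pe^{-\ii tH}q\|\le C\|q\|_{H^1}.
\end{equation}

\subsection{Notations}

In this subsection and in Sections \ref{sec3} and \ref{sec4}, $\tau>d-1$ and $\beta\in(0,1]$ are fixed, and constants $C$ depend only on $d,\tau,\beta$. Matrices carry the Hilbert--Schmidt norm $|\cdot|$, and $\la n\ra=\max(1,|n|)$.

\smallskip\noindent1) Let $\Gamma=\Z^d\times\{-1,0,1\}$. Given $\omega$ and $\varrho>0$, for $m=(n,l)\in\Z^{d+1}$ put
$$|m|:=|n|,\qquad \xi_m:=n\cdot\omega+2l\varrho.$$
For a $2\times2$ matrix function $F$ on $\T^d$, let $F_{(n,0)}$, $F_{(n,-1)}$, $F_{(n,1)}$ be the diagonal, strictly upper and strictly lower triangular parts of $\hat F_n$. Put $F_m=0$ for $m\notin\Gamma$. Then $(FG)_m=\sum_{m'}F_{m'}G_{m-m'}$, and the derivation
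$${\cal D}Y:=\partial_\omega Y-\varrho[J,Y]$$
acts by $({\cal D}Y)_m=\ii\xi_mY_m$.

\smallskip\noindent2) For $j\ge0$ put
$$N_j=2^j,\quad h_j=\gamma N_j^{-\tau},\quad \Gamma_j=\{m\in\Gamma:|m|\le N_j\},\quad b_j(m)=\frac{h_j}{h_j+|\xi_m|}.$$
If $\omega\in\DC(\gamma,\tau)$, the numbers $n\cdot\omega$ with $|n|\le N_j$ are $2^{-\tau}h_j$-separated, and $\sharp\Gamma_j\le CN_j^d$. Hence, for all $\varrho$, $K\ge1$ and $m'\in\Z^{d+1}$,
\begin{equation}\label{count}
\sharp\{m\in\Gamma_j:|\xi_m|\le Kh_j\}\le CK,\qquad \sum_{m\in\Gamma_j}b_j(m+m')\le C(j+1).
\end{equation}

\noindent3) We partition $\Gamma$ into the shells
$$\Delta_0=\{m\in\Gamma:|m|\le2\},\qquad \Delta_j=\{m\in\Gamma:\ jN_j<|m|\le(j+1)N_{j+1}\},\quad j\ge1.$$

\section{Reducibility of rough quasi-periodic cocycles}\label{sec3}

\subsection{Statement}

Let ${\cal I}_j$ be the set of finite sequences $\bi=(i_1,\dots,i_r)$, $r\ge0$, with entries in $\{0,\dots,j-1\}$. The empty sequence is included. For $\bi\in{\cal I}_j$ and $m_0=(n_0,l_0)\in\Delta_j$ put
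$$Q_{j,\bi}(m_0):=\sum_{m_1\in\Gamma_{i_1},\dots,m_r\in\Gamma_{i_r}}b_j(m_0+m_1+\dots+m_r)\prod_{\nu=1}^rb_{i_\nu}(m_\nu).$$
Given a non-negative sequence $a\in\ell^2(\Z^d)$, define $Z=Z_\gamma(\omega,\varrho)\in[0,\infty]$ by
\begin{equation}\label{Z}
Z^2:=\sum_{j\ge0}N_j^{2\tau+3\beta}\sum_{\bi\in{\cal I}_j}\ \prod_{\nu=1}^r\big(\kappa N_{i_\nu}^{-\beta}\big)\sum_{m_0\in\Delta_j}a_{n_0}^2\,Q_{j,\bi}(m_0).
\end{equation}
Here $\kappa=\kappa(d,\tau,\beta)>0$ is a small constant, chosen in Section \ref{sec4}.

\begin{Proposition}\label{kam}
There is $c_*=c_*(d,\tau,\beta)>0$ with the following property. Suppose that
\begin{equation}\label{dc2}
|\xi_m|\ge\gamma\la n\ra^{-\tau},\qquad m=(n,l)\in\Gamma\setminus\{0\}.
\end{equation}
For $|k-\varrho|\le\gamma/4$, let $A(k,\cdot)\in L^2(\T^d,su(1,1))$ have Fourier coefficients that are continuous in $k$ and satisfy $|\hat A_n(k)|\le\varepsilon a_n$. If $\varepsilon Z\le c_*\gamma$, then for some such $k$ there is $B:\T^d\to SU(1,1)$, with $\|B-I\|_{C^{\beta/2}}\le\frac14$, which conjugates $kJ+A(k,\cdot)$ to $\varrho J$.
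\end{Proposition}

Note that (\ref{dc2}) contains the condition $\omega\in\DC(\gamma,\tau)$. We assume the hypotheses of the proposition for the rest of this section.

\subsection{Norms adapted to the small divisors}

Let $p_j(m)=\max(1,2|m|/N_j)^{\tau+3}$. For matrix functions $F$ and $Y$, with $Y_m=0$ outside $\Gamma_j$, define
$$\|F\|_j^2:=h_j^{-2}\sum_mp_j(m)^2\,b_j(m)\,|F_m|^2,\qquad [Y]_j^2:=\sum_{m\in\Gamma_j}\frac{|Y_m|^2}{b_j(m)}.$$
The weight $h_j^{-2}b_j$ grows by at most $2^{2\tau}$ from $j$ to $j+1$. Also $p_{j+1}\le p_j$, and $p_{j+1}=2^{-\tau-3}p_j$ for $|m|>N_j$. Therefore
\begin{equation}\label{change}
\|F\|_{j+1}\le2^\tau\|F\|_j,\qquad \|F\|_{j+1}\le\tfrac18\|F\|_j\ \ {\rm if}\ F_m=0\ {\rm on}\ \Gamma_j.
\end{equation}
By (\ref{count}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{wiener}
\sum_m|Y_m|\le C\sqrt{j+1}\,[Y]_j.
\end{equation}

\begin{Lemma}\label{product}
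$\|YF\|_j+\|FY\|_j\le C\sqrt{j+1}\,[Y]_j\|F\|_j$.
\end{Lemma}
\begin{proof}
We drop the index $j$ from $h,b,p$ and put $f_m=h^{-1}p(m)b(m)^{1/2}|F_m|$. For $m'\in\Gamma_j$ we have $p(m)\le Cp(m-m')$ and
$$\frac{b(m)}{b(m-m')}\le1+\frac{|\xi_{m'}|}{h+|\xi_m|}\le1+\frac{b(m)}{b(m')}.$$
So $h^{-1}p(m)b(m)^{1/2}|(YF)_m|$ is at most a constant times
$$\sum_{m'\in\Gamma_j}|Y_{m'}|f_{m-m'}+b(m)^{\frac12}\sum_{m'\in\Gamma_j}\frac{|Y_{m'}|}{b(m')^{1/2}}f_{m-m'}.$$
The $\ell^2$ norm of the first term is controlled by Young's inequality and (\ref{wiener}). The square of the second is at most $[Y]_j^2\,b(m)\sum_{m'\in\Gamma_j}f_{m-m'}^2$. By (\ref{count}), its sum over $m$ is at most $C(j+1)[Y]_j^2\|f\|_{\ell^2}^2$. The product $FY$ is treated in the same way.
\end{proof}

Let $A^j$ be the part of $A$ with modes in $\Delta_j$. Put $\delta_j=\delta N_j^{-\beta}$, where $\delta\in(0,\frac14]$ is small in terms of $d,\tau,\beta$. The next lemma uses only the size of the $Y_i$, so it does not matter how they depend on $\omega$.

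\begin{Lemma}\label{input}
Let $Y_i$ have modes in $\Gamma_i$ and $[Y_i]_i\le\delta_i$ for $0\le i<j$. Put $B_j=e^{Y_0}\cdots e^{Y_{j-1}}$, $B_0=I$. Then
$$\|B_j^{-1}A^jB_j\|_j\le C\gamma^{-1}\varepsilon ZN_j^{-\beta}.$$
\end{Lemma}
\begin{proof}
Expand $B_j^{-1}A^jB_j=e^{-\ad Y_{j-1}}\cdots e^{-\ad Y_0}A^j$. This is a sum of the terms
$$X_\bi=\ad Y_{i_r}\cdots\ad Y_{i_1}A^j,\qquad\bi\in{\cal I}_j,$$
with coefficients of modulus at most $1$. By the Cauchy--Schwarz inequality in $(m_1,\dots,m_r)$,
$$|(X_\bi)_m|^2\le\prod_\nu(2\delta_{i_\nu})^2\sum_{m_\nu\in\Gamma_{i_\nu}}|A^j_{m-m_1-\dots-m_r}|^2\prod_\nu b_{i_\nu}(m_\nu).$$
The modes of $X_\bi$ satisfy $|m|\le(2j+2+r)N_j$, so $p_j(m)\le C^{r+1}(j+1)^{\tau+3}$ on them. Hence
$$\|X_\bi\|_j\le C(j+1)^{\tau+3}\,\frac{\varepsilon}{h_j}\prod_\nu(C\delta_{i_\nu})\Big(\sum_{m_0\in\Delta_j}a_{n_0}^2Q_{j,\bi}(m_0)\Big)^{\frac12}.$$
By (\ref{Z}), the last factor is at most $ZN_j^{-\tau-3\beta/2}\prod_\nu(\kappa^{-1/2}N_{i_\nu}^{\beta/2})$. Thus
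$$\|X_\bi\|_j\le C\gamma^{-1}\varepsilon ZN_j^{-\beta}\prod_\nu\big(C\delta N_{i_\nu}^{-\beta/2}\big).$$
If $C\delta\sum_iN_i^{-\beta/2}\le\frac12$, the sum of these products over $\bi$ is at most $2$.
\end{proof}

\subsection{KAM scheme}

\begin{proof}[Proof of Proposition \ref{kam}]
We construct nested compact intervals $I_j$. For $k\in I_j$ we construct a real number $\mu_j$ and $su(1,1)$-valued analytic functions $Y_0,\dots,Y_{j-1},F_j$, all continuous in $k$ in the norms above, such that:
\begin{itemize}
\item[(S1)] $Y_i$ has modes in $\Gamma_i$ and $[Y_i]_i\le\delta_i$ for $i<j$;
\item[(S2)] $B_j$ conjugates $kJ+A^0+\dots+A^j$ to $(\varrho+\mu_j)J+F_j$, and $\|F_j\|_j\le\frac12\delta_j$;
\item[(S3)] $\mu_j(I_j)=[-\delta_jh_j,\delta_jh_j]$.
\end{itemize}
For $j=0$ take $I_0=[\varrho-\delta\gamma,\varrho+\delta\gamma]$, $\mu_0=k-\varrho$ and $F_0=A^0$. Lemma \ref{input} gives (S2) if $c_*$ is small.

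Assume (S1)--(S3) at step $j$. Write $F_j=\mu'J+F'+F''$, where the three terms contain the modes $m=0$, $m\in\Gamma_j\setminus\{0\}$ and $m\notin\Gamma_j$ respectively. Each takes values in $su(1,1)$, and $|\mu'|\le\frac12\delta_jh_j$. Solve ${\cal D}Y_j=F'$ by
$$(Y_j)_m=\frac{F'_m}{\ii\xi_m},\qquad m\in\Gamma_j\setminus\{0\}.$$
Then $Y_j$ takes values in $su(1,1)$. By (\ref{dc2}), $|\xi_m|\ge h_j$ on these modes, so $|\xi_m|^{-1}\le2b_j(m)/h_j$. This gives $[Y_j]_j\le2\|F_j\|_j\le\delta_j$.

Since $\cal D$ is a derivation, $e^{Y_j}$ conjugates $\varrho J+G$ to
$$\varrho J+e^{-\ad Y_j}G-\sum_{r\ge0}\frac{(-\ad Y_j)^r}{(r+1)!}{\cal D}Y_j.$$
Take $G=\mu_jJ+F_j$. The conjugacy in (S2) then holds at step $j+1$ with
$$\mu_{j+1}=\mu_j+\mu',\qquad F_{j+1}=F''+R_j+B_{j+1}^{-1}A^{j+1}B_{j+1},$$
$$R_j=\sum_{r\ge1}(-\ad Y_j)^r\Big(\frac{G}{r!}-\frac{F'}{(r+1)!}\Big).$$
We have $\|G\|_j\le2\delta_j$, so Lemma \ref{product} gives $\|R_j\|_j\le C\sqrt{j+1}\,\delta_j^2$. By (\ref{change}) and Lemma \ref{input},
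$$\|F_{j+1}\|_{j+1}\le\tfrac1{16}\delta_j+C\sqrt{j+1}\,\delta_j^2+Cc_*N_{j+1}^{-\beta}\le\tfrac12\delta_{j+1},$$
provided that $\delta$, and then $c_*$, are small. These choices do not depend on $j$.

The range of the continuous function $\mu_{j+1}$ on $I_j$ contains $[-\frac12\delta_jh_j,\frac12\delta_jh_j]$. Since $\tau>1$, we have $\delta_{j+1}h_{j+1}\le\frac12\delta_jh_j$. So (S3) holds at step $j+1$ on some compact interval $I_{j+1}\subset I_j$. This completes the induction.

Take $k\in\bigcap_jI_j$. By (\ref{wiener}), $\|Y_j\|_{C^{\beta/2}}\le C\delta\sqrt{j+1}\,N_j^{-\beta/2}$. Hence $B_j$ converges in $C^{\beta/2}$ to some $B$ with $\|B-I\|_{C^{\beta/2}}\le C\delta\le\frac14$. Moreover
$$\sum_m|(F_j)_m|^2\le\delta_j^2\sup_{m\in\Gamma}\frac{h_j(h_j+|\xi_m|)}{p_j(m)^2}\le\delta_j^2\,h_j(1+2\varrho+|\omega|N_j)\longrightarrow0.$$
Also $\mu_j\to0$ and $A^0+\dots+A^j\to A$ in $L^2$. So we can pass to the limit in (S2).
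\end{proof}

\section{Some integrals over the frequencies}\label{sec4}

For $D\ge1$ let $\Omega_D=\{\omega\in\DC(\gamma,\tau):|\omega|\le D\}$.

\begin{Proposition}\label{Zbound}
If $\kappa=\kappa(d,\tau,\beta)$ is small enough, the following hold for every $\varrho>0$.
\begin{itemize}
\item[\rm(a)] If $\tau-1+4\beta\le2s$, then $\displaystyle\int_{\Omega_D}Z_\gamma(\omega,\varrho)^2\,d\omega\le CD^d\sum_n\la n\ra^{2s}a_n^2$.
\item[\rm(b)] For every $\omega\in\DC(\gamma,\tau)$, $\ Z_\gamma(\omega,\varrho)\le C\sup_n\la n\ra^{\tau+2\beta}a_n$.
\end{itemize}
\end{Proposition}

Part (a) rests on the following lemma. Its proof uses the fact that, as $\omega$ moves in the direction $n_0$, the divisor $\xi_{m_0}$ moves faster than all the divisors of the earlier steps together.

\begin{Lemma}\label{average}
For $\bi\in{\cal I}_j$ and $m_0\in\Delta_j$,
$$\int_{\Omega_D}Q_{j,\bi}(m_0)\,d\omega\le CD^d\,(j+1)N_j^{-\tau-1}\prod_{\nu=1}^r\big(C(i_\nu+1)\big).$$
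\end{Lemma}
\begin{proof}
By (\ref{count}),
\begin{equation}\label{trivial}
\sum_{m_1,\dots,m_r}\prod_\nu b_{i_\nu}(m_\nu)\le\prod_\nu\big(C(i_\nu+1)\big).
\end{equation}
If $r\ge j$, this proves the lemma, because $b_j\le1\le2^{(\tau+1)r}N_j^{-\tau-1}$. So let $r<j$. Then
\begin{equation}\label{fast}
|n_0|\ge(r+1)N_j,\qquad |m_\nu|\le\tfrac12N_j\quad(1\le\nu\le r).
\end{equation}

For an integer $U\ge0$ put $\eta(u)=2^uh_i$ if $0\le u<U$, and $\eta(U)=\infty$. Then
\begin{equation}\label{dyadic}
b_i(m)\le2\sum_{u=0}^U2^{-u}\,\one\{|\xi_m|\le\eta(u)\}.
\end{equation}
Apply this to each $b_{i_\nu}$ with $U=di_\nu$, and to $b_j$ with $U=U_0:=\lceil(\tau+1)j\rceil$. Denote the summation indices by $u_\nu$ and $u_0$, and the radii by $\eta_\nu$ and $\eta_0$. The term $u_0=U_0$ is a constant not exceeding $2N_j^{-\tau-1}$, and is handled by (\ref{trivial}).

Fix $u_0<U_0$ and $u_1,\dots,u_r$. Let ${\cal N}(\omega)$ be the number of $(m_1,\dots,m_r)\in\prod_\nu\Gamma_{i_\nu}$ with
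\begin{equation}\label{tuple}
|\xi_{m_\nu}|\le\eta_\nu\quad(1\le\nu\le r),\qquad|\xi_{m_0+\dots+m_r}|\le\eta_0.
\end{equation}
We claim that on each line $\Lambda\subset\R^d$ parallel to $n_0$,
\begin{equation}\label{line}
\int_{\Lambda\cap\Omega_D}{\cal N}\le\frac{4\eta_0}{N_j}\prod_{\nu=1}^r(C2^{u_\nu}).
\end{equation}

Relabel so that $\eta_1\ge\dots\ge\eta_r$, and let $r'$ be the number of these radii that are at least $\eta_0$. Then (\ref{tuple}) implies
\begin{equation}\label{partial}
|\xi_{m_0+\dots+m_{\nu-1}}|\le(r+1)\eta_\nu\quad(1\le\nu\le r'),\qquad|\xi_{m_0+\dots+m_{r'}}|\le(r+1)\eta_0.
\end{equation}
By (\ref{fast}), each of these partial sums is an affine function on $\Lambda$ whose slope is at least $\frac12(r+1)N_j$ in modulus.

We count, one index at a time, the $(m_1,\dots,m_{r'})$ that occur in a solution of (\ref{tuple}) at some point of $\Lambda\cap\Omega_D$. Suppose $m_1,\dots,m_{\nu-1}$ are given, with $\nu\le r'$. If $\eta_\nu=\infty$, there are at most $\sharp\Gamma_{i_\nu}\le C2^{u_\nu}$ choices for $m_\nu$. Otherwise (\ref{partial}) confines $\omega$ to a segment of length at most $4\eta_\nu/N_j$ that does not depend on $m_\nu$. On this segment $\xi_{m_\nu}$ varies by at most $2\eta_\nu$. Fix one point of $\Omega_D$ in the segment. Every possible $m_\nu$ satisfies $|\xi_{m_\nu}|\le3\eta_\nu$ at that point, so by (\ref{count}) there are again at most $C2^{u_\nu}$ choices.

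Once $m_1,\dots,m_{r'}$ are chosen, (\ref{partial}) confines $\omega$ to a segment of length at most $4\eta_0/N_j$. At each point of $\Omega_D$ in it, each remaining $m_\nu$ has at most $C2^{u_\nu}$ possible values. This proves (\ref{line}).

Multiply (\ref{line}) by the coefficients $2^{r+1}2^{-u_0-\dots-u_r}$ from (\ref{dyadic}) and sum over the indices. Since $2^{-u_0}\eta_0=h_j\le N_j^{-\tau}$, the result is at most $CU_0N_j^{-\tau-1}\prod_\nu(C(i_\nu+1))$. It remains to integrate over the lines that meet $\{|\omega|\le D\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Zbound}]
Let $C$ be a constant for which Lemma \ref{average} and (\ref{trivial}) hold. Choose $\kappa$ so that $\kappa C\sum_i(i+1)N_i^{-\beta}\le\frac12$. Then
$$\sum_{\bi\in{\cal I}_j}\prod_\nu\big(\kappa N_{i_\nu}^{-\beta}\,C(i_\nu+1)\big)\le2.$$
By Lemma \ref{average}, the integral in (a) is at most
$$CD^d\sum_j(j+1)N_j^{\tau-1+3\beta}\sum_{m_0\in\Delta_j}a_{n_0}^2.$$
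Since $\la n_0\ra\ge N_j$ on $\Delta_j$, part (a) follows.

For (b), cover $\Delta_j$ by $C(j+1)^d$ translates of $\Gamma_j$ and sum over $m_0$ first. By (\ref{count}) and (\ref{trivial}),
$$\sum_{m_0\in\Delta_j}Q_{j,\bi}(m_0)\le C(j+1)^{d+1}\prod_\nu\big(C(i_\nu+1)\big).$$
If $a_n\le\la n\ra^{-\tau-2\beta}$, this gives $Z^2\le C\sum_j(j+1)^{d+1}N_j^{-\beta}\le C$.
\end{proof}

\section{Construction of Bloch waves}\label{sec5}

We prove parts (1) and (2) of Theorem \ref{thm1}. Let $a_n=|\hat V_n|$. In case (A) choose $\tau\in(d-1,2s+1)$, which is possible exactly when $s>\frac{d-2}2$, and then $\beta$ with $\tau-1+4\beta\le2s$. In case (B) choose $\beta\le\epsilon/2$.

Almost every $\omega$ lies in $\DC(\gamma,\tau)$ for all small $\gamma$. By Proposition \ref{Zbound} and Fubini's theorem, after removing a null set of $\omega$ in case (A),
\begin{equation}\label{finite}
\omega\in\DC(\gamma,\tau)\quad{\rm and}\quad\int_0^\infty\frac{Z_\gamma(\omega,\varrho)^2}{1+\varrho^2}\,d\varrho<\infty\qquad\mbox{for all small }\gamma\in\{1,\tfrac12,\tfrac13,\dots\}.
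\end{equation}

Fix such an $\omega$. Let $S$ be the set of $E=k^2$, $k>0$, for which $kJ+\lambda k^{-1}VM$ is conjugated to $\rho(E)J$ by some $B$ with $\|B-I\|_{C^{\beta/2}}\le\frac14$. These $B$ range in a set that is compact for the uniform norm, and the set of pairs $(E,B)$ is closed. So $S$ is closed in $(0,\infty)$, and $B=B_E$ can be chosen as a Borel function of $E$.

If $B$ is continuous and conjugates $kJ+\lambda k^{-1}VM$ to $\varrho J$, integration along the flow shows that for almost every $\theta$,
\begin{equation}\label{floquet}
x\mapsto B(\theta+\omega x)e^{\varrho xJ}\quad\mbox{is a fundamental matrix of (\ref{system}) with }E=k^2.
\end{equation}
If $V$ is continuous, this holds for every $\theta$. For fixed $\theta$, property (\ref{floquet}) passes to limits of $(k,\varrho,B)$ with $B$ converging uniformly. Using a countable dense set of such triples, we get one null set of $\theta$ that serves for all of them.

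The two columns in (\ref{floquet}) give the solutions $u,\bar u$ in (2), with $f_E=B_{11}+B_{21}$. The spectral statement in (2) follows from (F1), once we know that $|S|>0$.

\begin{Lemma}\label{lip}
If $B$ is continuous, $\sup|B-I|\le\frac14$, and $B$ conjugates $kJ+\lambda k^{-1}VM$ to $\varrho J$, then
$$|\rho(E)-\varrho|\le C|E-k^2|/k,\qquad E\in\R.$$
\end{Lemma}
\begin{proof}
Let $w$ solve (\ref{system}) with $w_2=\bar w_1\neq0$, and put $z=B(\theta+\omega x)^{-1}w$. Then $z_2=\bar z_1$ and $z'=(\varrho J+O(|E-k^2|/k))z$. So $(\arg z_1)'=\varrho+O(|E-k^2|/k)$. Since $|w_1/z_1-1|\le\frac12$, the difference $\arg w_1-\arg z_1$ is bounded.
\end{proof}

Suppose that $\varrho$ satisfies (\ref{dc2}) and
\begin{equation}\label{small}
2|\lambda|\,Z_\gamma(\omega,\varrho)\le c_*\gamma\varrho.
\end{equation}
By (\ref{dc2}), $2\varrho\ge\gamma$, so $k\ge\varrho/2$ whenever $|k-\varrho|\le\gamma/4$. Hence Proposition \ref{kam} applies to $A=\lambda k^{-1}VM$ with $\varepsilon=2|\lambda|/\varrho$. By Lemma \ref{lip} the resulting $k$ has $\rho(k^2)=\varrho$. Thus $\varrho\in\rho(S)$.

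By (\ref{finite}), the measure of the set of $\varrho\in[R,R+1]$ that violate (\ref{small}) tends to $0$ as $R\to\infty$, and also as $\lambda\to0$.

If $\varrho\in[R,R+1]$ violates (\ref{dc2}), then $|n\cdot\omega-2\varrho|<\gamma\la n\ra^{-\tau}$ for some $n$ with $n\cdot\omega\in[2R-1,2R+3]$. Such $n$ satisfy $|n|\ge(2R-1)/|\omega|$, and at most $C_\omega N^{d-1}$ of them have $\la n\ra\le N$. So these $\varrho$ form a set of measure at most $C_\omega\gamma(1+R)^{d-1-\tau}$.

This proves (1); for the limit $\lambda\to0$ we let $\gamma\to0$ afterwards. By Lemma \ref{lip}, the restriction of $\rho$ to $S$ is locally Lipschitz. Since $|\rho(S)|>0$, we conclude that $|S|>0$.

\section{Linear growth of the diffusion norm}\label{sec6}

We prove part (3) of Theorem \ref{thm1}. The upper bound follows from (\ref{RS}). For the lower bound, the method of \cite{Z} differentiates the Bloch waves in $E$. Ours are only known to be measurable in $E$, so we estimate the current through the points $x=\pm vt$ instead.

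Let $g$ be the transform (\ref{transform}) of $q(0)$, and suppose $\one_S(H)q(0)\ne0$. By (F1) there is a compact set $K\subset S$ on which $\frac{d\mu}{dE}g$ is bounded and for which $q_K(t):=\one_K(H)q(t)$ is not zero. By (\ref{floquet}),
\begin{equation}\label{expansion}
q_K(x,t)=\sum_\pm\int_\R e^{-\ii tE}e^{\pm\ii\rho(E)x}g_\pm(E,\theta+\omega x)\,dE.
\end{equation}
Here $g_\pm(E,\phi)$ is bounded, measurable, continuous in $\phi\in\T^d$, and zero for $E\notin K$. In particular $\{g_\pm(\cdot,\phi):\phi\in\T^d\}$ is compact in $L^2(\R)$. The derivative $\partial_xq_K$ has an expansion of the same form.

\begin{Lemma}\label{minimal}
$\displaystyle\lim_{v\to0^+}\limsup_{t\to\infty}\int_{|x|\le vt}|q_K(x,t)|^2dx=0$.
\end{Lemma}
\begin{proof}
By the Riemann--Lebesgue lemma, the mass of $q_K(t)$ in a fixed interval tends to $0$ as $t\to\infty$. By Plancherel's theorem, $\int|\partial_xq_K(x,t)|^2dt\le C$ uniformly in $x$. The identity $\partial_t|q_K|^2=-2\partial_x\Im(\bar q_K\partial_xq_K)$ therefore gives
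\begin{equation}\label{flux}
\int_{|x|\le vt}|q_K(x,t)|^2dx\le C\sum_{x=\pm vt}\Big(\int_t^\infty|q_K(x,t')|^2dt'\Big)^{\frac12}.
\end{equation}
For $t'\ge t$, the mean of $|e^{\ii ht'}-1|^2$ over $h\in[0,2/t]$ is at least $1$. So for $G\in L^2(\R)$,
$$\int_t^\infty|\hat G(t')|^2dt'\le C\sup_{0\le h\le2/t}\|G(\cdot+h)-G\|_{L^2}^2.$$
Apply this to $G=e^{\pm\ii\rho x}g_\pm(\cdot,\theta+\omega x)$ with $|x|=vt$. By compactness, translating $g_\pm$ contributes $o(1)$ as $t\to\infty$. Since $\rho$ is monotone, translating the phase contributes at most
$$C\int_K\min\Big\{1,\ vt\big(\rho(E+2/t)-\rho(E)\big)\Big\}^2dE.$$
As $t\to\infty$ this tends to $C\int_K\min\{1,2v\rho'(E)\}^2dE$. The latter tends to $0$ with $v$, because $\rho'$ is finite almost everywhere. Now use (\ref{expansion}) and (\ref{flux}).
\end{proof}

For every $v>0$,
$$\|q_K(0)\|^2=\la q_K(t),q(t)\ra\le\|\one_{|x|\le vt}\,q_K(t)\|\,\|q(0)\|+\|q_K(0)\|\,\frac{\|q(t)\|_D}{vt}.$$
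For small $v$, Lemma \ref{minimal} gives $\liminf_{t\to\infty}t^{-1}\|q(t)\|_D\ge\frac v2\|q_K(0)\|>0$.

Finally, let $q(0)$ have compact support, so that $g$ is entire. If $\one_S(H)q(0)=0$, then $g=0$ almost everywhere on $S$ by (F1). Since $|S|>0$, this forces $g\equiv0$ and $q(0)=0$. Theorem \ref{thm1} is proved.

\section{Potentials below the threshold}\label{sec7}

\subsection{A spectral gap}

Let $\pi$ be the left regular representation of $SL(2,\R)$.

\begin{Lemma}\label{gap}
Let $\Psi:\R^3\to SL(2,\R)$ be smooth. Suppose that $\Psi(0)^{-1}\Psi$ has $C^2$ norm at most $C_0$ on the unit ball, and Jacobian at least $1/C_0$ in modulus at $0$. Let $z\in\R^3$ have independent centred Gaussian entries with standard deviations in $[\sigma/C_0,C_0\sigma]$. Then
$$\|\mathbb E\,\pi(\Psi(z))\|\le1-c\sigma^2\qquad{\rm for}\ 0<\sigma\le c,$$
where $c=c(C_0)>0$.
\end{Lemma}
\begin{proof}
We may assume $\Psi(0)=I$. Let $U_r$ be the ball of radius $r$ about $I$ in a left invariant Riemannian metric. By the inverse function theorem, the law of $g=\Psi(z)$ dominates a fixed multiple of the normalized Haar measure on $U_{2r}$, for some $r$ comparable to $\sigma$.

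Let $\|f\|=1$, $f_0=\mathbb E\,\pi(g)f$, and
$$\eta^2:=1-\|f_0\|^2=\mathbb E\|\pi(g)f-f_0\|^2.$$
For $h\in U_r$ we have
$$\|\pi(h)f-f\|\le\|\pi(gh)f-f_0\|+\|\pi(g)f-f_0\|.$$
Average over $g\in U_r$ with respect to Haar measure, which is bi-invariant. This gives $\|\pi(h)f-f\|\le C\eta$. Each element of $U_1$ is a product of at most $C/\sigma$ elements of $U_r$, so $\sup_{h\in U_1}\|\pi(h)f-f\|\le C\eta/\sigma$. Since $U_1$ generates the non-amenable group $SL(2,\R)$, this supremum is bounded below by a positive constant. Hence $\eta\ge c\sigma$.
\end{proof}

For any random $T\in SL(2,\R)$ and any $K$,
\begin{equation}\label{compact}
\mathbb P(\|T\|\le K)\le C_K\|\mathbb E\,\pi(T)\|.
\end{equation}
To see this, pair $\pi(T)\one_{U_1}$ with the indicator function of $\{g:\|g\|\le K\}\,U_1$.

\subsection{Absence of absolutely continuous spectrum}

Choose $s'$ and $\nu$ with $s<s'$ and $2s'+1<\nu<d-1$, and put $L_N=N^\nu$. Let $(\varphi_i)$ be a smooth non-negative partition of unity on $\T^d$, formed by $N^d$ translates of a fixed bump rescaled to size $1/N$. With independent standard Gaussians $\zeta_i$, put
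\begin{equation}\label{W}
W_N=N^{-s'}\sum_i\zeta_i\varphi_i.
\end{equation}
Then $\|W_N\|_{C^s}\le CN^{s-s'}\max_i|\zeta_i|$, which tends to $0$ in probability.

\begin{Lemma}\label{growth}
Let $V_0\in{\cal C}^s$, and let $T$ be the fundamental matrix for $V=V_0+W_N$. For almost every $\omega$ and all $\theta$, $E$, $K$ and $\lambda\ne0$,
$$\lim_{N\to\infty}\mathbb P\big(\|T(L_N,E)\|\le K\big)=0.$$
\end{Lemma}
\begin{proof}
Pick $\nu'$ with $\frac1{d-1}<\nu'<\frac1\nu$. By the Borel--Cantelli lemma, almost every $\omega$ satisfies ${\rm dist}(n,\R\omega)\ge c|n|^{-\nu'}$ for $n\in\Z^d\setminus\{0\}$. Since $\nu\nu'<1$, it follows that for large $N$ the times $x\in[0,L_N]$ at which $\theta+\omega x$ lies in a given ${\rm supp}\,\varphi_i$ form a set of diameter $O(1/N)$.

Cut $[0,L_N]$ into blocks of a small fixed length $\ell$ and one shorter remainder. In the interior of each block take three disjoint closed intervals $I_1<I_2<I_3$, in the same relative positions for all blocks. For such an interval $I$, let ${\cal J}_I$ be the set of $i$ whose support meets $\theta+\omega I$. For large $N$ these sets are pairwise disjoint, and $\sharp{\cal J}_I$ is comparable to $N$. Put
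$$\chi_I=\sum_{i\in{\cal J}_I}\varphi_i,\qquad z_I=\frac{N^{-s'}}{\sharp{\cal J}_I}\sum_{i\in{\cal J}_I}\zeta_i,\qquad W^\perp=W_N-\sum_Iz_I\chi_I.$$
Along the orbit segment, $\chi_I$ equals $1$ on $I$ and vanishes outside an $O(1/N)$ neighbourhood of $I$. The $z_I$ are independent Gaussians with standard deviation comparable to
$$\sigma=N^{-s'-1/2},$$
and they are independent of $W^\perp$. With probability tending to $1$ we have $\sup|W^\perp|\le1$. Condition on such a $W^\perp$.

The transfer matrices of the blocks are now independent, and each has the form $\Psi(z_{I_1},z_{I_2},z_{I_3})$. Let $u_1,u_2$ be the fundamental solutions on a block for $z=0$. Then
$$\Psi(0)^{-1}\partial_a\Psi(0)=\lambda\int\chi_{I_a}(\theta+\omega x)\begin{pmatrix}-u_1u_2&-u_2^2\\u_1^2&u_1u_2\end{pmatrix}dx,\qquad a=1,2,3,$$
where the integral is over the block. For $x_1<x_2<x_3$, the determinant of the three vectors $(u_1^2,u_1u_2,u_2^2)(x_a)$ equals
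\begin{equation}\label{vandermonde}
\prod_{a<b}\big(u_1(x_a)u_2(x_b)-u_1(x_b)u_2(x_a)\big).
\end{equation}
Each factor is the value at $x_b$ of the solution with Cauchy data $(0,1)$ at $x_a$. It is at least $\frac12(x_b-x_a)$ if $\ell$ is small in terms of $E,\lambda,V_0$. So Lemma \ref{gap} applies to every block, with $C_0$ independent of the block and of $N$.

By independence, the conditional expectation of $\pi(T(L_N,E))$ has norm at most $(1-c\sigma^2)^{\lfloor L_N/\ell\rfloor}$. This tends to $0$, because $\sigma^2L_N=N^{\nu-2s'-1}\to\infty$. Now apply (\ref{compact}).
\end{proof}

For $K\in\mathbb N$, let ${\cal O}_K$ be the set of $V\in{\cal C}^s$ for which there is $x_K>0$ with
$$\big|\{(\lambda,\omega,\theta,E):\ |\lambda|,|\omega|,|E|\le K,\ \|T(x_K,E)\|\le K\}\big|<2^{-K}.$$
For fixed $x_K$ this measure is upper semicontinuous in $V$, so ${\cal O}_K$ is open. For $V=V_0+W_N$ and $x_K=L_N$ its expectation tends to $0$, by Lemma \ref{growth} and dominated convergence. So ${\cal O}_K$ is dense.

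Let $V\in\bigcap_K{\cal O}_K$. By the Borel--Cantelli lemma, $\|T(x_K,E)\|\to\infty$ for almost every $(\lambda,\omega,\theta,E)$. Replacing $\omega$ by $-\omega$ gives the same on the negative half-line. By Fubini's theorem and (F3), $H$ has no absolutely continuous spectrum for almost every $(\lambda,\omega,\theta)$.

\subsection{Absence of ballistic transport}

The next lemma finishes the proof of Theorem \ref{thm2}. It adapts the time reversal argument of Simon \cite{Si90} from point spectrum to singular spectrum.

\begin{Lemma}
Fix $V,\lambda,\omega$, and suppose that $H$ has no absolutely continuous spectrum for almost every $\theta$. Then $\int\|e^{-\ii tH}q\|_D^2\,d\theta=o(t^2)$ for every admissible $q$.
\end{Lemma}
\begin{proof}
Write $A_t=t^{-1}\int_0^te^{\ii t'H}Ae^{-\ii t'H}dt'$. By (\ref{RS}) we have to show that $\int\|P_tq\|^2d\theta\to0$. Let $\Pi=\one_{(-\infty,R]}(H)$ and $\Pi'=\one_{(-\infty,R+1]}(H)$. By (\ref{RS}) and dominated convergence, $\int\|P_t(1-\Pi)q\|^2d\theta\to0$ as $R\to\infty$, uniformly in $t$.

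The bounded operator $A'=(1-\Pi')P\Pi$ is the commutator of $H$ with the bounded operator $\int_0^\infty e^{-uH}A'e^{uH}du$. Hence $\|A'_t\|=O(1/t)$. Since $P_t\Pi=A'_t+A_t\Pi$ with $A=\Pi'P\Pi'$, it remains to show that $\int\|A_t\Pi q\|^2d\theta\to0$.

On uniformly bounded measurable families of operators that are covariant under translations, consider the Hilbert norm
$$|||A|||^2=\int_{\T^d}\|A\one_{[0,1]}\|_{HS}^2\,d\theta.$$
It is finite for our $A$, and covariance gives $|||A^*|||=|||A|||$. So conjugation by $e^{\ii tH}$ is a strongly continuous unitary group on the completion. By the mean ergodic theorem, $A_t$ and $A_{-t}$ converge to the same limit. They are uniformly bounded, so along a subsequence and for almost every $\theta$ both converge strongly to one bounded operator $A_\infty$, which commutes with $H$.

By (F2), $H$ has simple spectrum. Thus $A_\infty$ is a function of $H$ and equals its transpose. On the other hand $H^T=H$ and $P^T=-P$, so $(A_t)^T=-A_{-t}$. Therefore $A_\infty=0$, and $|||A_t|||\to0$.

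It follows that $\int\|A_t\one_{[-L,L]}\|^2d\theta\to0$ for each $L$. Since $\int\|\one_{|x|>L}\Pi q\|^2d\theta\to0$ as $L\to\infty$, the lemma follows.
\end{proof}

\appendix
\section{The lattice model}\label{app}

We prove Theorem \ref{thm3}.

\medskip\noindent{\bf Above the threshold.} Let $V\in H^s(\T^d)$ with $s>\frac d2$, so that $V$ is continuous. Let $E=2\cos k$ with $k\in[\frac34,\frac94]$. A change of basis, smooth in $k$, turns the one-step transfer matrix of (\ref{lattice}) into $e^{kJ}\exp(\lambda V(\theta)M_k)$, with $M_k\in su(1,1)$ nilpotent.

Take $\alpha\in[0,2\pi]^d$ and a real $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. On $\T^{1+d}$ define
$$A(k,2\pi y,\theta)=\lambda\chi(y)V(\theta-y\alpha)\,e^{ykJ}M_ke^{-ykJ},\qquad0\le y<1.$$
Over the frequency $\omega=(2\pi,\alpha)$, the time-one map of $w'=(kJ+A)w$ starting at $(0,\theta)$ is this transfer matrix. Integration by parts in $y$ gives, uniformly in $k$ and $\alpha$,
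$$|\hat A_{(n_0,n)}|\le C|\lambda|a_{(n_0,n)},\qquad a_{(n_0,n)}:=|\hat V_n|\,(1+|n_0|/\la n\ra)^{-s-1},\quad n_0\in\Z.$$
We have $\sum\la(n_0,n)\ra^{2s-1}a_{(n_0,n)}^2\le C\|V\|_{H^s}^2$ and $s-\frac12>\frac{(d+1)-2}2$. So Proposition \ref{Zbound}(a) applies in dimension $d+1$. For almost every $(\omega,\varrho)$ there is thus a $\gamma$ for which (\ref{dc2}) holds and $Z_\gamma<\infty$.

By Fubini's theorem there is $c\in[1,2]$ such that this is true at $(c(2\pi,\alpha),c\varrho)$ for almost every $(\alpha,\varrho)$. Apply Proposition \ref{kam} to the system multiplied by $c$. For almost every $\alpha$ and all small $|\lambda|$, we get a set of $\varrho\in[1,2]$ of positive measure, and for each of them a value $k(\varrho)$, such that $kJ+A$ is conjugated to $\varrho J$ by some $B$ with $\sup|B-I|\le\frac14$.

Since $kJ+A$ is Lipschitz in $k$, the proof of Lemma \ref{lip} gives $|\varrho-\varrho'|\le C|k(\varrho)-k(\varrho')|$. So the values $k(\varrho)$ do not form a null set. Thus, for every $\theta$, the energies at which all solutions are bounded have positive measure, and (F1) applies.

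\medskip\noindent{\bf Below the threshold.} Choose $s'>s$ and $\nu$ with $2s'<\nu<d$. Let $L_N=\lfloor N^\nu\rfloor$, and define $W_N$ by (\ref{W}). For almost every $\alpha$ and every $\nu'>1/d$ we have ${\rm dist}(n\alpha,2\pi\Z^d)\ge cn^{-\nu'}$ for $n\ge1$. So for large $N$ the values $W_N(\theta+n\alpha)$, $1\le n\le L_N$, are independent Gaussians with standard deviation comparable to $\sigma=N^{-s'}$.

Group the sites in blocks of three. By the discrete form of (\ref{vandermonde}), the Jacobian of a block centred at $n$ is a fixed non-zero multiple of $\lambda^3(E-\lambda V_0(\theta+n\alpha))$. Let $\lambda\ne0$. Unless $\lambda V_0\equiv E$, equidistribution shows that this Jacobian is bounded away from zero on a positive proportion of the blocks. Lemma \ref{gap} applies to those blocks, and the others contribute operators of norm at most $1$. Since $\sigma^2L_N\to\infty$, the conclusion of Lemma \ref{growth} holds for almost every $(\lambda,\alpha,\theta,E)$. The Baire argument of Section \ref{sec7} and (F3) finish the proof.

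\end{document}
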